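\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,algorithm,hyperref}

\newtheorem{defn}{Definition}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newcommand{\eps}{\epsilon}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\Exp}{\mathrm{Exp}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\fail}{\mathrm{fail}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Search}{\textsc{Search}}

\title{An Optimal Centralized Local Algorithm\\ for the Sparse Spanning Graph Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A local algorithm for the sparse spanning graph problem receives an edge of a connected
$n$-vertex graph and must tell, after few queries to the graph, whether the edge lies in one
fixed connected spanning subgraph with at most $(1+\eps)n$ edges. For graphs of bounded degree
$\Delta$, Levi, Ron, and Rubinfeld proved that $\Omega(\sqrt n)$ queries are necessary. The best
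known upper bound, due to Lenzen and Levi, is $\tilde O(n^{2/3})\cdot\poly(\Delta/\eps)$.

We close this gap with an algorithm that makes $O(\sqrt n)\cdot\poly(\Delta/\eps)$ queries on
every graph. Its output always has stretch $O(\log n)\cdot\poly(\Delta/\eps)$. For constant
$\Delta$ and $\eps$, both bounds are optimal up to a constant factor. A variant without a stretch
guarantee makes $\tilde O(\Delta\sqrt n/\eps^3)$ queries.
\end{abstract}

\section{Introduction}

The Centralized Local model~\cite{RTVX} is meant for graphs that are too large to be read, let
alone to have a solution written down. An algorithm in this model is asked for one piece of the
solution at a time and may inspect a small part of the input to produce it. Different invocations
have a random seed in common, but nothing else. Their answers must nevertheless fit together.

We study the task of thinning out a connected graph without disconnecting it. One cannot insist on
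a spanning tree, since telling a path from a cycle takes linearly many queries. Levi, Ron, and
Rubinfeld therefore proposed to allow $\eps n$ additional edges.

\begin{defn}[\cite{LRR}]
A \emph{Local Sparse Spanning Graph (LSSG) algorithm} is given $n$, $\Delta$, $\eps>0$, a random
seed, and query access to the incidence lists of a connected graph $G=(V,E)$ with $n$ vertices and
maximum degree at most $\Delta$. On input $e\in E$ it reports whether $e\in E'$, where
$E'\subseteq E$ depends only on $G$ and the seed, and
\begin{enumerate}
\item $H=(V,E')$ is connected;
\item $|E'|\le(1+\eps)n$ with high probability (w.h.p.), that is, with probability at least
$1-n^{-c}$ for any constant $c>0$ fixed in advance.
\end{enumerate}
\end{defn}

The main measure is the \emph{query complexity}, the largest number of queries to $G$ spent on one
edge. We also consider the \emph{stretch} of $H$, the largest distance in $H$ between the endpoints
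of an edge of $G$.

\subsection{Our Contribution}

We determine the query complexity of the problem on bounded-degree graphs. Theorem~\ref{thm:main}
gives an LSSG algorithm with query complexity $O(\sqrt n)\cdot\poly(\Delta/\eps)$ and stretch
$O(\log n)\cdot\poly(\Delta/\eps)$. For constant $\Delta$ and $\eps$, it compares to earlier work
as follows.\footnote{$\tilde O$ suppresses factors polylogarithmic in $n$. The lower bound on the
stretch holds because there are connected $4$-regular graphs of girth $\Omega(\log n)$, from which
some edge must be removed when $\eps<1$.}
\begin{center}
\begin{tabular}{lccc}
 & queries & time and seed length & stretch\\ \hline
Lenzen and Levi~\cite{LL} & $\tilde O(n^{2/3})$ & $\tilde O(n^{2/3})$ & $O(\log^2 n)$ w.h.p.\\
Theorem~\ref{thm:main} & $O(\sqrt n)$ & $\tilde O(\sqrt n)$ & $O(\log n)$ always\\
lower bound & $\Omega(\sqrt n)$~\cite{LRR} & & $\Omega(\log n)$
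\end{tabular}
\end{center}
The polynomials in $\Delta/\eps$ have large degree, and we have not optimized them. In particular,
the stretch in~\cite{LL} depends more mildly on these parameters than ours. For graphs of large
degree, Theorem~\ref{thm:degree} gives a second LSSG algorithm, with query complexity
$\tilde O(\Delta\sqrt n/\eps^3)$ but no bound on the stretch.

Regard $\Delta$ and $\eps$ as constants. The main algorithm rests on the following ideas.
\begin{itemize}
\item We keep a sparse \emph{base graph} unconditionally, and we discard any other edge only after
finding a short path between its endpoints in the base graph. Connectivity and stretch are then
immediate, and the searches made for different edges need no coordination.
\item The base graph consists of a forest and a small random sample of the edges. The forest lets
us contract $G$ to $N$ clusters of constant size, where $N/n$ is a small constant.
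\item To find a path, we run random walks of length $O(\log n)$ from both endpoints and wait for
them to meet. Our main lemma says that in \emph{every} multigraph of suitably bounded degree on $N$
nodes, all but $O(N)$ edges can be bypassed either in this way or by a shallow breadth first search
(BFS). No expansion is assumed. Instead, as the entropy of a walk cannot exceed $\ln N$, walks from
the two ends of a typical edge have nearly the same distribution.
\item Comparing only the last nodes of the walks would cost $O(\sqrt n\log n)$ queries. We save the
logarithm by comparing entire trajectories. This needs the walks to escape quickly from the nodes
they visit, which holds on the dense part of the edges that the BFS cannot bypass.
\item Edges outside the sample behave like edges inside it. Hence the main lemma, applied to the
sample, also bounds the number of other edges whose search fails.
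\end{itemize}

\subparagraph*{Relation to Property Testing.}
Each negative answer of the main algorithm comes with a cycle of length
$O(\log n)\cdot\poly(\Delta/\eps)$ through the input edge. In a connected graph with at least
$(1+2\eps)n$ edges, trying $O(\Delta/\eps)$ random entries of the incidence lists thus finds a cycle
with constant probability, using $O(\sqrt n)\cdot\poly(\Delta/\eps)$ queries. Czumaj et
al.~\cite{CGRSSS} find some cycle with $\tilde O(\sqrt n)$ queries. We find one through each of all
but $(1+\eps)n$ edges.

\subsection{Related work}

Levi, Ron, and Rubinfeld~\cite{LRR} introduced the problem and proved the $\Omega(\sqrt n)$ lower
bound for constant $\Delta$ and $\eps$. They nearly matched it on graphs with very high expansion.
On minor-free graphs~\cite{LRR} and on graphs that expand poorly everywhere~\cite{LMRRS}, the query
complexity does not depend on $n$.

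The closest result to ours is that of Lenzen and Levi~\cite{LL}, who gave the first sublinear
algorithm for all bounded-degree graphs. It is based on Voronoi cells around random centers. Parter
et al.~\cite{PRVY} extended the approach to spanners with stretch $O(k^2)$ and
$\tilde O(n^{1+1/k})$ edges, using $\tilde O(\Delta^4n^{2/3})$ queries. Arviv et al.~\cite{ACLP}
reduced this to $O(\Delta^2n^{2/3})$, and with adjacency queries to
$O(\Delta^2n^{2/3-(1.5-\alpha)/k})$ for any constant $\alpha>0$. For subgraphs of near-linear size,
the exponent thus remained $2/3$. Bodwin and Fleischmann~\cite{BF} study a model that permits
preprocessing in time near-linear in $n$.

Random walks were applied to the problem by Levi, Medina, and Tubul~\cite{LMT}. They achieve
$\tilde O(\sqrt n/\phi^2)$ queries on graphs of conductance at least $\phi$ and also treat
clusterable graphs. Under the same conductance assumption, Peng and Wang~\cite{PW} obtain a spanning
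tree. They list the bound of~\cite{LL} as the one available for general graphs.

Several of our tools are adapted from other settings. Finding cycles by colliding walks goes back to
Goldreich and Ron~\cite{GR}. Lemma~\ref{lem:promise} is a weighted second moment argument in the
spirit of Lyons, Peres, and Schramm~\cite{LPS}. Lemma~\ref{lem:entropy} is a finite version of the
entropy method for random walks, see Benjamini et al.~\cite{BDKY}. The truncation in
Lemma~\ref{lem:green} is familiar from spectral profile bounds~\cite{GMT}. The use of the sample
follows Chan's backwards analysis~\cite{Chan} of the sampling lemma of Karger, Klein, and
Tarjan~\cite{KKT}. To make it work w.h.p., we use the forward and reverse martingale argument of
Aden-Ali et al.~\cite{ACSZ}. Local versions of Kruskal's algorithm appear in~\cite{LRR,LMRRS}.

\section{Preliminaries}\label{sec:prel}

The input $G$ is a simple graph on $V=[n]$. A query $(v,i)$ returns the $i$-th neighbor of $v$, or
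reports that there is none. We assume $\Delta\ge2$ and $\eps\le1$. The \emph{rank} of an edge
$\{u,v\}$ with $u<v$ is the position of $(u,v)$ in lexicographic order.

\subparagraph*{Multigraphs.}
Throughout, $B$ denotes a loopless multigraph with $N\le n$ nodes and maximum degree at most $D$.
It need not be connected. We identify $B$ with its edge set and regard two parallel edges as a cycle
of length $2$. The Laplacian $L$ of $B$ is the symmetric matrix with
$f^\top Lf'=\sum_{\{x,y\}\in B}(f(x)-f(y))(f'(x)-f'(y))$. We write $\one_A$ and $\one_x$ for the
indicator vectors of a set $A$ and a node $x$.

\subparagraph*{Random walks.}
Fix $\gamma\in(0,1/2]$. Before each step, a \emph{walk} on $B$ stops with probability $\gamma$. If
it does not stop, it traverses each incident edge with probability $1/D$ and stays in place with the
remaining probability. Let $g(x,y)$ be the expected number of times $t\ge0$ at which a walk from $x$
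is at $y$. Then
\begin{equation}\label{eq:green}
g=\sum_{t\ge0}(1-\gamma)^t\Big(I-\frac LD\Big)^t=(\gamma I+\mu L)^{-1},
\qquad\text{where }\mu=\frac{1-\gamma}{D}\in\Big[\frac1{2D},\frac1D\Big].
\end{equation}
The matrix $g$ is symmetric and positive definite. Its entries are nonnegative and its rows sum to
$1/\gamma$. The node at which a walk from $x$ stops has distribution $p_x=\gamma g\one_x$.

\section{A Search that Works under a Promise}\label{sec:promise}

Let $d$ be the least power of two with $d\ge400\Delta/\eps$, and let $D=d^5$. Let $1/\gamma$ be the
least power of two with $1/\gamma\ge200D^5\ln n$, and let $h$ be the least integer with
$d^h\ge\gamma^{-2}$. Put
\[
M=\big\lceil256D^2+64D^4\gamma\sqrt n\,\big\rceil
\qquad\text{and}\qquad
T=\big\lceil\gamma^{-1}\ln(32D^2)\big\rceil .
\]
The procedure $\Search(B,u,v)$ looks for a path between two nodes $u$ and $v$ of $B$.
\begin{enumerate}
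\item Run a BFS to depth $h$ from each of $u$ and $v$. Succeed if some node is reached by both.
\item Run $M$ walks from $u$ and $M$ walks from $v$, all independent, cutting off each walk after
$T$ steps. Succeed if some node is visited from both sides, and fail otherwise.
\end{enumerate}
For an edge $e$ with endpoints $u$ and $v$, let $\fail(B,e)$ be the probability that
$\Search(B,u,v)$ fails.

We say that $(B,u,v)$ \emph{satisfies the promise} if there is a set $U$ of nodes such that
\begin{align}
\sum_{y\in U}g(x,y)^2&\le4D^4\quad\text{for all }x\in U,\tag{P1}\label{P1}\\
\sum_{x\in U}\min\{p_u(x),p_v(x)\}&\ge\frac1{2D}.\tag{P2}\label{P2}
\end{align}
By~\eqref{P2}, the walks from the two sides meet often in expectation. Condition~\eqref{P1} keeps
these meetings from occurring only in rare, large bursts.

\subsection{Success Probability}

\begin{lem}\label{lem:promise}
If $(B,u,v)$ satisfies the promise, then $\Search(B,u,v)$ fails with probability at most $1/D$.
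\end{lem}
\begin{proof}
Write $a(x)=g(u,x)$, $b(x)=g(v,x)$, and $\nu(x)=\min\{a(x),b(x)\}$. Let $\theta=1/(4D\gamma n)$ and
$W=\{x\in U:\nu(x)\ge\theta\}$. By~\eqref{P2},
\[
S:=\sum_{x\in W}\nu(x)\ge\frac1{2D\gamma}-n\theta=\frac1{4D\gamma}.
\]
For $x\in W$, let $w(x)=1/\max\{a(x),b(x)\}$. Pointwise on $W$ we have
\begin{equation}\label{eq:weights}
wab=\nu,\qquad wa\le1,\qquad wb\le1,\qquad w\le1/\theta,\qquad 1\le\nu/\theta .
\end{equation}
Suppose first that the walks are not cut off. Let $\ell_u(x)$ and $\ell_v(x)$ be the total numbers
of visits to $x$ by the walks from $u$ and from $v$, and let
$Z=\sum_{x\in W}w(x)\ell_u(x)\ell_v(x)$. Then $\Exp[Z]=M^2S$.

For a single walk from $u$, the expected number of pairs of times $s\le t$ at which it is at $x$ and
at $y$, respectively, is $a(x)g(x,y)$. Treating pairs of distinct walks and single walks separately,
we get
\[
\Exp[\ell_u(x)\ell_u(y)]\le M^2a(x)a(y)+Mg(x,y)\big(a(x)+a(y)\big).
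\]
The same holds for $\ell_v$ with $b$ in place of $a$. As $\ell_u$ and $\ell_v$ are independent,
$\Exp[Z^2]$ is at most the sum over $x,y\in W$ of $w(x)w(y)$ times the product of these two bounds.
We expand the product and apply~\eqref{eq:weights}.
\begin{itemize}
\item The terms with $M^4$ sum to $M^4S^2=\Exp[Z]^2$.
\item The coefficient of $M^3$ for the pair $(x,y)$ is
\[
g(x,y)w(x)w(y)\big[a(x)a(y)(b(x)+b(y))+b(x)b(y)(a(x)+a(y))\big],
\]
which is at most $2g(x,y)(\nu(x)+\nu(y))$. The rows of $g$ sum to $1/\gamma$, so these coefficients
sum to at most $4S/\gamma$.
\item The coefficient of $M^2$ is $g(x,y)^2w(x)w(y)(a(x)+a(y))(b(x)+b(y))$, which is at most
\[
g(x,y)^2\Big(\frac{\nu(x)}\theta+\frac{\nu(y)}\theta+2\Big)
\le2g(x,y)^2\,\frac{\nu(x)+\nu(y)}\theta .
\]
By~\eqref{P1}, these coefficients sum to at most $16D^4S/\theta$.
\end{itemize}
Thus $\Var[Z]\le4M^3S/\gamma+16D^4M^2S/\theta$, and Chebyshev's inequality gives
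\[
\Pr\big[Z\le\Exp[Z]/2\big]\le\frac{16}{M\gamma S}+\frac{64D^4}{M^2\theta S}
\le\frac{64D}M+\frac{1024D^6\gamma^2n}{M^2}\le\frac1{2D}.
\]

Now define $Z'\le Z$ in the same way as $Z$, counting only visits up to time $T$. In expectation, a
walk makes at most $(1-\gamma)^T/\gamma\le1/(32D^2\gamma)$ visits after time $T$. As $wa\le1$ and
$wb\le1$, it follows that $\Exp[Z-Z']\le2M^2/(32D^2\gamma)$. By Markov's inequality,
\[
\Pr\big[Z-Z'\ge\Exp[Z]/2\big]\le\frac1{8D^2\gamma S}\le\frac1{2D}.
\]
If the search fails, then $Z'=0$, and so one of these two events occurs.
\end{proof}

\subsection{Removing the Promise}

We next show that in any multigraph, most edges $e$ either lie on a short cycle or have endpoints
that satisfy the promise in $B-e$. The first two lemmas do not depend on our choice of parameters.
They hold for every degree bound $D$ and every $\gamma\in(0,1/2]$.

\begin{lem}\label{lem:entropy}
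$\sum_{\{u,v\}\in B}\|p_u-p_v\|_1^2\le2D\gamma N\ln N$.
\end{lem}
\begin{proof}
Fix a node $x$ and let $f=p_x$. This distribution is positive on the component of $x$ and vanishes
elsewhere. By~\eqref{eq:green}, $\mu Lf=\gamma(\one_x-f)$. Taking the inner product with $\ln f$ on
the component of $x$ gives
\[
\mu\sum_{\{u,v\}}\big(f(u)-f(v)\big)\big(\ln f(u)-\ln f(v)\big)
=\gamma\ln f(x)+\gamma\sum_yf(y)\ln\frac1{f(y)}\le\gamma\ln N,
\]
where the sums range over the edges and nodes of the component. The logarithmic mean is at most the
arithmetic mean, so $(s-t)(\ln s-\ln t)\ge2(s-t)^2/(s+t)$ for $s,t>0$. We apply this inequality, sum
over $x$, and use $p_x(u)=p_u(x)$. With the convention $0/0=0$, we obtain
\[
\sum_{\{u,v\}\in B}\ 2\sum_x\frac{(p_u(x)-p_v(x))^2}{p_u(x)+p_v(x)}
\le\frac\gamma\mu N\ln N\le2D\gamma N\ln N .
\]
Since $\sum_x(p_u(x)+p_v(x))=2$, the Cauchy--Schwarz inequality shows that the term of the edge
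$\{u,v\}$ is at least $\|p_u-p_v\|_1^2$.
\end{proof}

The distributions $p_u$ and $p_v$ might be close only because of the edge $\{u,v\}$ itself. The
following identity measures the effect of deleting it.

\begin{lem}\label{lem:delete}
Let $e=\{u,v\}\in B$ and $\chi=\one_u-\one_v$, and let $g'$ be the matrix~\eqref{eq:green} for
$B-e$. For every vector $z$,
\[
\gamma g'z=\gamma gz+\mu\,(\chi^\top g'z)\,(p_u-p_v).
\]
\end{lem}
\begin{proof}
We have $g^{-1}-(g')^{-1}=\mu\chi\chi^\top$. Multiplying by $g$ on the left and by $g'$ on the right
yields $g'-g=\mu g\chi\chi^\top g'$. It remains to note that $\gamma g\chi=p_u-p_v$.
\end{proof}

\begin{lem}\label{lem:green}
Suppose that $B$ has a subgraph $Y$ with node set $U$, minimum degree at least $3d$, and no cycle of
length at most $2h$. Then $B$ and $U$ satisfy~\eqref{P1}.
\end{lem}
\begin{proof}
Let $A\subseteq U$ with $|A|\le d^h$. We claim that $A$ spans at most $d|A|$ edges of $Y$.
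Otherwise, repeatedly deleting nodes of degree at most $d$ from $Y[A]$ leaves a nonempty graph of
minimum degree at least $d+1$. In this graph, more than $d^h$ non-backtracking paths of length $h$
start at any given node. They end at distinct nodes, as there is no cycle of length at most $2h$.
This contradicts $|A|\le d^h$ and proves the claim. Hence at least $3d|A|-2d|A|\ge2|A|$ edges of $Y$
leave $A$.

Fix $x\in U$. Let $f=g\one_x$ and $\sigma=(\sum_{y\in U}f(y)^2)^{1/2}$. Define $\varphi$ on $U$ by
$\varphi(y)=\max\{f(y)-\gamma,0\}$. The entries of $f$ sum to $1/\gamma$, so the support of
$\varphi$ has at most $\gamma^{-2}\le d^h$ nodes. We apply the previous paragraph to the sets
$\{y:\varphi(y)^2>t\}$, integrate over $t>0$, and use the Cauchy--Schwarz inequality:
\[
2\|\varphi\|_2^2\le\sum_{\{y,z\}\in Y}|\varphi(y)^2-\varphi(z)^2|
\le\Big(\sum_{\{y,z\}\in Y}(\varphi(y)-\varphi(z))^2\Big)^{1/2}\big(2D\|\varphi\|_2^2\big)^{1/2}.
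\]
As $|\varphi(y)-\varphi(z)|\le|f(y)-f(z)|$ and $Y\subseteq B$, this gives
$\|\varphi\|_2^2\le\frac D2f^\top Lf$. By~\eqref{eq:green},
\[
\mu f^\top Lf\le f^\top g^{-1}f=f(x)\le\sigma,
\]
and so $\|\varphi\|_2^2\le D^2\sigma$. Finally, $f^2\le\varphi^2+2\gamma f$ holds pointwise on $U$.
Summing, we get $\sigma^2\le D^2\sigma+2$, which implies $\sigma\le2D^2$.
\end{proof}

We can now prove the main lemma. Note that $B$ may have as many as $d^5N/2$ edges.

\begin{lem}\label{lem:main}
Every loopless multigraph $B$ with $N\le n$ nodes and maximum degree at most $D$ satisfies
\[
\sum_{e\in B}\fail(B-e,e)\le4dN .
\]
\end{lem}
\begin{proof}
If $e$ lies on a cycle of length at most $2h$, then the BFS in $B-e$ succeeds and $e$ contributes
nothing. The other edges form a subgraph without such cycles. From this subgraph, repeatedly delete
a node of current degree at most $3d$, together with its edges. At most $3dN$ edges are deleted. Let
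$Y$ be the remaining graph and $U$ its node set. If $Y$ is empty, we are done. Otherwise it has
minimum degree at least $3d+1$.

Let $g$ and $p$ refer to walks on $B$. We set aside two more groups of edges. The first consists of
the edges $\{u,v\}$ with $\|p_u-p_v\|_1>1/(10D^2)$. By Lemma~\ref{lem:entropy}, there are at most
$200D^5\gamma N\ln N\le N$ of them. The second consists of the edges incident to
$A=\{x\in U:p_x(U)<1/D\}$. The matrix $\gamma g$ is positive definite and has the all-ones vector as
an eigenvector with eigenvalue $1$. Therefore
\[
\frac{|A|^2}N\le\one_A^\top(\gamma g)\one_A=\sum_{x\in A}p_x(A)\le\frac{|A|}D .
\]
Thus $|A|\le N/D$, and the second group has at most $N$ edges as well.

Let $e=\{u,v\}\in Y$ belong to neither group, and let $g'$ and $p'$ refer to $B-e$. We show that
$(B-e,u,v)$ satisfies the promise with the set $U$. Lemma~\ref{lem:green}, applied to
$Y-e\subseteq B-e$, gives~\eqref{P1}. In particular, $0\le g'(x,y)\le2D^2$ for $x,y\in\{u,v\}$. For
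$x\in\{u,v\}$, Lemma~\ref{lem:delete} with $z=\one_x$ then gives
\[
\|p'_x-p_x\|_1=\mu\,|g'(u,x)-g'(v,x)|\cdot\|p_u-p_v\|_1\le2D\|p_u-p_v\|_1 .
\]
Consequently,
\begin{align*}
\sum_{x\in U}\min\{p'_u(x),p'_v(x)\}
&\ge p_u(U)-\|p'_u-p_u\|_1-\|p'_v-p_v\|_1-\|p_v-p_u\|_1\\
&\ge\frac1D-\frac{4D+1}{10D^2}\ge\frac1{2D},
\end{align*}
which is~\eqref{P2}. By Lemma~\ref{lem:promise}, $\fail(B-e,e)\le1/D$. There are at most $DN/2$ such
edges, so the whole sum is at most $3dN+2N+N/2\le4dN$.
\end{proof}

\section{The Algorithm for General Graphs}\label{sec:general}

In this section we describe $H$ from a global point of view. We assume that $n\ge d^{28}$ and that
all random choices are independent. Both assumptions are removed in Section~\ref{sec:local}.

\subsection{The Underlying Partition}

\subparagraph*{The forest.}
Let $K=d^4$. For $e\in E$, let $G_{<e}$ be the graph on $V$ formed by the edges of smaller rank. We
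put $e$ into $F$ if, for at least one of its endpoints, the component of that endpoint in $G_{<e}$
has fewer than $K$ vertices and does not contain the other endpoint.

The edge of largest rank on a cycle is never in $F$, so $F$ is a forest. Moreover, every tree of
$(V,F)$ has at least $K$ vertices. Indeed, suppose that the vertex set $C$ of a tree is smaller, and
let $e$ be the edge of least rank leaving $C$ in $G$. The component in $G_{<e}$ of its endpoint in
$C$ is contained in $C$. Hence $e\in F$, a contradiction.

\subparagraph*{Segments.}
Replace each edge of $F$ by two opposite arcs. The \emph{successor} of the arc $(u,v)$ is $(v,w)$,
where $w$ follows $u$ in the cyclic order, by identifier, of the neighbors of $v$ in $F$. This rule
arranges the arcs of each tree in a single cycle, its Euler tour, of length at least $2(K-1)\ge K$.

Each arc is \emph{marked} with probability $d^{-3}$. An arc is a \emph{breakpoint} if it is marked
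or if none of its $K-1$ predecessors on the tour is marked. Cutting the tours in front of every
breakpoint divides them into \emph{segments}. There is a breakpoint among any $K$ consecutive arcs,
so each segment has at most $K$ arcs.

\subparagraph*{Clusters.}
Assign each vertex $v$ to the segment that contains the arc from $v$ to its smallest neighbor in
$F$. The vertices assigned to a segment, if there are any, form a \emph{cluster}. A cluster has at
most $K$ vertices, and any two of them are at distance less than $K$ in $F$. The path between them
may leave the cluster, which does no harm because all of $F$ will be kept.

\begin{lem}\label{lem:clusters}
With probability at least $1-\exp(-\sqrt n)$, the number $N$ of clusters is at most $5n/d^3$.
\end{lem}
\begin{proof}
It suffices to count breakpoints. There are fewer than $2n$ arcs, and each is a breakpoint with
probability at most $d^{-3}+(1-d^{-3})^{K-1}\le d^{-3}+\exp(1-d)\le2d^{-3}$. The expected count is
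thus at most $4n/d^3$. Changing one mark changes the count by at most $K$. By the bounded differences
inequality~\cite{McD}, the count exceeds its expectation by $t=n/d^3$ with probability at most
$\exp(-2t^2/(2nK^2))=\exp(-n/d^{14})\le\exp(-\sqrt n)$.
\end{proof}

\subsection{The Edge Set}

Let $E^*\subseteq E$ be the set of edges that join different clusters. We view each subset of $E^*$
as a loopless multigraph whose nodes are the $N$ clusters. Its maximum degree is at most
$\Delta K\le D$.

Let $R$ be the least power of two with $R\ge2\Delta n$, and let $J=R/d$. Every edge $e$ receives a
uniformly random \emph{label} $\tau(e)\in\{1,\dots,R\}$ and a uniformly random \emph{level}
$j(e)\in\{J,\dots,2J-1\}$. Write $B_j=\{e\in E^*:\tau(e)\le j\}$. The set $E'$ consists of
\begin{enumerate}
\item the edges of $F$;
\item the edges of $B_{2J}$;
\item each edge $e\in E^*\setminus B_{2J}$ for which $\Search$, run in $B_{j(e)}$ on the two
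clusters joined by $e$, fails. Each edge has its own random choices for the walks.
\end{enumerate}
A common level for all edges would suffice to bound $|E'|$ in expectation. The random levels make
the bound hold w.h.p.\ at no cost in queries.

\subsection{Sparsity}

\begin{lem}\label{lem:sparse}
$\Pr\big[|E'\setminus F|>\eps n/2\big]\le3\exp(-\sqrt n)$.
\end{lem}
\begin{proof}
By Lemma~\ref{lem:clusters}, we may fix a partition with $N\le5n/d^3$. Let $\Lambda=4dN$, and let
$X$ be the number of edges taken by the third rule. Define
\[
\Phi_j=\sum_{e\in E^*\setminus B_j}\fail(B_j,e)
\qquad\text{and}\qquad
\Phi=\frac1J\sum_{j=J}^{2J-1}\Phi_j .
\]
We will use that $\exp(s)\le1+2s$ and $\exp(-s)\le1-s/2$ for $s\in[0,1]$. Given the labels, $X$ is a
sum of independent indicators whose means add up to at most $\Phi$. Therefore
\begin{equation}\label{eq:X}
\Exp\big[\exp(X/(16d))\big]\le\Exp\big[\exp(\Phi/(8d))\big].
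\end{equation}
For $J<j\le2J$, let $\xi_j=\fail(B_{j-1},e)$ if $B_j\setminus B_{j-1}$ consists of a single edge
$e$, and let $\xi_j=0$ otherwise. Put $\xi=\sum_{j=J+1}^{2J}\xi_j$. We bound $\xi$ from above by
revealing the labels in decreasing order, and from below by revealing them in increasing order.

First condition on $B_j,B_{j+1},\dots,B_R$. These sets determine $\xi_{j+1},\dots,\xi_{2J}$, and
each edge of $B_j$ has label $j$ with conditional probability $1/j$. By Lemma~\ref{lem:main}, the
conditional expectation of $\xi_j$ is at most $\frac1j\sum_{e\in B_j}\fail(B_j-e,e)\le\Lambda/J$.
That of $\exp(\xi_j)$ is thus at most $\exp(2\Lambda/J)$. Taking these conditional expectations one
after the other gives
\begin{equation}\label{eq:back}
\Exp[\exp(\xi)]\le\exp(2\Lambda).
\end{equation}

Next condition on $B_1,\dots,B_{j-1}$. These sets determine $\xi_i$ and $\Phi_i$ for all $i<j$. The
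labels of the edges outside $B_{j-1}$ are independent and uniform on $\{j,\dots,R\}$, a set of size
at least $R/2\ge2|E^*|$. Each such edge is therefore the only edge of $E^*$ with label $j$ with
probability at least $1/(2R)$. The conditional expectation of $\xi_j$ is thus at least
$\Phi_{j-1}/(2R)$, and that of $\exp(\Phi_{j-1}/(4R)-\xi_j)$ is at most $1$. As $J/R=1/d$, we obtain
\begin{equation}\label{eq:forth}
\Exp\big[\exp(\Phi/(4d)-\xi)\big]\le1 .
\end{equation}

By the Cauchy--Schwarz inequality, \eqref{eq:back} and~\eqref{eq:forth} imply
$\Exp[\exp(\Phi/(8d))]\le\exp(\Lambda)$. We have $16d\Lambda\le320n/d$, so~\eqref{eq:X} and Markov's
inequality give $\Pr[X\ge336n/d]\le\exp(-n/d^2)$.

The size of $B_{2J}$ is binomial with mean at most $\Delta n/d$. By Chernoff's bound, it exceeds
$2\Delta n/d$ with probability at most $\exp(-\Delta n/(3d))$. Both error probabilities are at most
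$\exp(-\sqrt n)$. If neither event occurs, then $|E'\setminus F|\le(336+2\Delta)n/d\le\eps n/2$.
\end{proof}

\subsection{Connectivity and Stretch}

\begin{lem}\label{lem:stretch}
For every outcome of the random choices, $H$ is connected and has stretch
$O(\log n)\cdot\poly(\Delta/\eps)$.
\end{lem}
\begin{proof}
Let $\{u,v\}\in E\setminus E'$. If $u$ and $v$ lie in the same cluster, their distance in $F$ is
less than $K$. Otherwise the search for this edge succeeded, so the two clusters are joined by a
path of at most $2\max\{h,T\}$ edges of $B_{2J}\subseteq E'$. Each cluster on this path can be
crossed using fewer than $K$ edges of $F$. The distance between $u$ and $v$ in $H$ is hence at most
$(2\max\{h,T\}+1)K=O(\log n)\cdot\poly(d)$. As $G$ is connected, so is $H$.
\end{proof}

\section{The Local Algorithm}\label{sec:local}

It remains to evaluate membership in $E'$ with few queries and a short seed.

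\begin{algorithm}[ht]
\caption{LSSG with $O(\sqrt n)\cdot\poly(\Delta/\eps)$ queries}\label{alg:main}
\textbf{Input:} an edge $e=\{u,v\}$ of $G$, with $u<v$.\\
\textbf{Output:} \textbf{true} if $e\in E'$, and \textbf{false} otherwise.
\begin{enumerate}
\item If $n<\max\{d^{28},n_0\}$, where $n_0$ is a constant depending on $c$, read all of $G$ and
answer according to its minimum spanning tree with respect to the ranks.
\item If $e\in F$, return \textbf{true}.
\item Compute the clusters $C_u$ and $C_v$ of $u$ and $v$. If $C_u=C_v$, return \textbf{false}.
\item If $\tau(e)\le2J$, return \textbf{true}.
\item Run $\Search(B_{j(e)},C_u,C_v)$ with the random choices that belong to $e$. Return
\textbf{false} if it succeeds and \textbf{true} if it fails.
\end{enumerate}
\end{algorithm}

\begin{thm}\label{thm:main}
Algorithm~\ref{alg:main} solves the LSSG problem on every connected graph with $n$ vertices and
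maximum degree at most $\Delta$. For every seed, it makes $O(\sqrt n)\cdot\poly(\Delta/\eps)$
queries per edge, and its output has stretch $O(\log n)\cdot\poly(\Delta/\eps)$. Its running time
and seed length are $\tilde O(\sqrt n)\cdot\poly(\Delta/\eps)$.
\end{thm}
\begin{proof}
If Step~1 applies, then $n\le\poly(\Delta/\eps)$ and all claims are immediate. Otherwise the
algorithm answers according to the set $E'$ of Section~\ref{sec:general}, and
Lemma~\ref{lem:stretch} gives connectivity and stretch.

\emph{Queries.} To decide whether an edge $e$ is in $F$, we explore $G_{<e}$ from each endpoint
until the component is exhausted or $K$ vertices have been seen. This takes $O(K\Delta)$ queries.
The successor or predecessor of an arc is found with $O(\Delta)$ such tests, and the cluster of a
vertex is found by following the tour for $O(K)$ arcs. We name a cluster by its smallest vertex.
With $\poly(d)$ queries we can therefore list, in order of rank, the edges of $B_j$ at a given
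cluster, together with the clusters they lead to.

The two BFS runs visit $O(D^{h+1})$ clusters. By the minimality of $h$,
\[
D^h=(d^h)^5\le d^5\gamma^{-10}=O(\log^{10}n)\cdot\poly(d).
\]
The walks take at most $2MT=O(\sqrt n+\log n)\cdot\poly(d)$ steps, since the factor $\gamma$ in $M$
cancels the factor $1/\gamma$ in $T$. Altogether, one invocation makes at most
$Q=O(\sqrt n)\cdot\poly(d)$ queries and reads at most $Q$ random choices.

\emph{Seed length.} Each random choice is a mark, a label, a level, or the stopping decision or
direction in a given step of a given walk of a given edge. It has an address of $O(\log n)$ bits.
Since $d$, $D$, $R$, $J$, and $1/\gamma$ are powers of two, it can be generated exactly from
$O(\log n)$ uniform bits. Take a field of characteristic two and size $\poly(n)$ that can encode
both addresses and values. Let $r=\lceil(c+1)\log_2n\rceil$. The seed is a uniformly random
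polynomial of degree less than $rQ$ over this field, and each choice is read from the value of the
polynomial at its address. The choices are then $rQ$-wise independent, and the seed has
$O(Q\log^2n)$ bits.

We check that sparsity is preserved. The quantity $|E'\setminus F|^r$ is a sum of products of $r$
indicators of the form $[e\in E'\setminus F]$. Each product is computed by a decision tree that reads
at most $rQ$ random choices. Its expectation is therefore the same as under full independence. By
Lemma~\ref{lem:sparse}, for $n_0$ large enough,
\[
\Exp\big[|E'\setminus F|^r\big]\le(\eps n/2)^r+3\exp(-\sqrt n)\,n^{2r}\le2(\eps n/2)^r .
\]
Markov's inequality gives $\Pr[|E'\setminus F|>\eps n]\le2^{1-r}\le n^{-c}$. As $|F|<n$, we have
$|E'|\le(1+\eps)n$ w.h.p.

\emph{Running time.} We process each BFS layer by layer and advance all walks in lockstep. The
random choices are then requested in $(h+T)\cdot\poly(d)=O(\log n)\cdot\poly(d)$ batches of size at
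most $Q$. A polynomial of degree less than $s$ can be evaluated at $s$ points with
$s\cdot\poly(\log s)$ field operations~\cite[Chapter~10]{GG}, so a batch takes time $\tilde O(Q)$.
Common nodes are detected by sorting. The total time is $\tilde O(\sqrt n)\cdot\poly(d)$.
\end{proof}

\subsection{Graphs of Large Degree}

If stretch is of no concern, Lemmas~\ref{lem:entropy} and~\ref{lem:delete} can be applied to $G$
without any clusters. This makes the dependence on $\Delta$ linear. Here we bound only the number of
queries and do not restrict the length of the seed.

\begin{thm}\label{thm:degree}
There is an LSSG algorithm with query complexity $O(\Delta\sqrt n\,\eps^{-3}\log^4n)$ on all
connected graphs with $n$ vertices and maximum degree at most $\Delta$.
\end{thm}
\begin{proof}
We may assume that $n$ is large and $\eps\ge n^{-1/2}$, since otherwise we can read all of $G$. In
this proof the parameters are
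\[
D=\Delta,\qquad\rho=12/\eps,\qquad\gamma=\frac{\eps}{36(1+\rho)^2\Delta\ln^2n},\qquad
M=\lceil20\sqrt n\,\rceil .
\]
The seed specifies a uniformly random order on all pairs of vertices, and hence an order
$e_1,\dots,e_m$ on $E$. Let $G_i=(V,\{e_1,\dots,e_i\})$. On input $e_i=\{u,v\}$, we perform
$\Theta(\log n)$ independent trials. A trial runs $M$ walks from $u$ and $M$ walks from $v$ in
$G_{i-1}$, each cut off after $\Theta(\gamma^{-1}\log n)$ steps. We discard $e_i$ if and only if, in
some trial, a walk from $u$ and a walk from $v$ end at the same vertex.

A step costs one query: we pick a random index in $[\Delta]$ and traverse the corresponding edge if
it exists and precedes $e_i$. This gives the claimed query complexity. The endpoints of a discarded
edge are connected by earlier edges, so $H$ is connected by induction on $i$. To bound $|E'|$, we
distinguish three kinds of edges.

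\emph{Edges of high resistance.} Let $A$ be the set of edges $e_i$ whose endpoints have effective
resistance at least $\rho$ in $G_{i-1}$. The resistance is infinite for exactly $n-1$ edges, namely
those that merge two components. Write $|A|=n-1+s$. Insert the edges of $A$ in order into the empty
graph on $V$, and track the number of maximal spanning forests. The current graph always has the
same components as the corresponding $G_i$. An edge that merges two components leaves the number
unchanged. By Kirchhoff's formula, any other edge multiplies it by one plus the current resistance
between its endpoints. By Rayleigh monotonicity, this resistance is at least the one in $G_{i-1}$
(see~\cite[Chapters~2 and~4]{LP} for both facts). If $s>0$, it follows that
\[
\rho^s\le\binom{n-1+s}{s}\le\Big(\frac{3(n+s)}s\Big)^s .
\]
Hence $s\le3n/(\rho-3)\le\eps n/3$.

\emph{Rough edges.} Call an edge $\{u,v\}$ of a subgraph of $G$ \emph{rough} in that subgraph if the
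walks on it satisfy $\|p_u-p_v\|_1>1/(1+\rho)$. By Lemma~\ref{lem:entropy}, every subgraph has at
most $\Lambda=\eps n/(18\ln n)$ rough edges. Let $X$ be the number of indices $i$ for which $e_i$ is
rough in $G_i$. Given $e_{i+1},\dots,e_m$, the edge $e_i$ is uniform among the edges of $G_i$, so it
is rough with probability at most $\Lambda/i$. As in~\eqref{eq:back},
\[
\Exp[\exp(X)]\le\exp\Big(2\Lambda\sum_{i=1}^m\frac1i\Big)\le\exp(6\Lambda\ln n)=\exp(\eps n/3).
\]
Thus $X\le2\eps n/3$, except with probability $\exp(-\eps n/3)\le\exp(-\sqrt n/3)$.

\emph{All other edges.} Suppose that $e_i=\{u,v\}$ is neither in $A$ nor rough in $G_i$. Let
unprimed symbols refer to $G_i$ and primed ones to $G_{i-1}$. The vector $\chi=\one_u-\one_v$ is
orthogonal to the kernel of $L'$, and the resistance between $u$ and $v$ equals
$\chi^\top(L')^+\chi$, where $(L')^+$ is the pseudoinverse. Hence
\[
0\le\mu\chi^\top g'\chi=\chi^\top\Big(\frac\gamma\mu I+L'\Big)^{-1}\chi\le\chi^\top(L')^+\chi<\rho .
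\]
Lemma~\ref{lem:delete} with $z=\chi$ gives $\|p'_u-p'_v\|_1\le(1+\rho)\|p_u-p_v\|_1\le1$. Writing
$a=p'_u$ and $b=p'_v$, this means that $\sum_x\min\{a(x),b(x)\}\ge1/2$.

Consider one trial without the cutoff. Let $k_u(x)$ and $k_v(x)$ count the walks from $u$ and from
$v$ that stop at $x$. Let $Z=\sum_xk_u(x)k_v(x)/\max\{a(x),b(x)\}$, omitting terms with denominator
$0$. Then $\Exp[Z]\ge M^2/2$. We have $\Exp[k_u(x)k_u(y)]\le M^2a(x)a(y)+Ma(x)[x=y]$, and likewise
for $k_v$. Therefore
\[
\Var[Z]\le\sum_x\frac{M^3a(x)b(x)(a(x)+b(x))+M^2a(x)b(x)}{\max\{a(x),b(x)\}^2}\le2M^3+M^2n .
\]
By Chebyshev's inequality, $\Pr[Z=0]\le8/M+4n/M^2\le1/2$. With suitable constants in the number of
trials and in the cutoff, a union bound shows that w.h.p.\ no walk is cut off and every edge of this
third kind is discarded.

We conclude that w.h.p.\ $|E'|\le|A|+X\le(1+\eps)n$.
\end{proof}

\end{document}
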